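\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\ve}{\varepsilon}
\newcommand{\Lip}{\mathrm{Lip}}
\newcommand{\dist}{\operatorname{dist}}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}

\title{Periodic and global solutions of the\\ Wheeler--Feynman equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study point charges with half-retarded, half-advanced interaction by means of the Fokker action functional. We prove that any two opposite charges have non-circular periodic orbits, with eccentricity close to any given number in $(0,1)$, and that highly charged ions with any number of electrons have non-rigid periodic orbits. We also obtain global solutions with prescribed weakly relativistic initial data, for any number of like charges and for two opposite charges. The main tool is a minimax theorem on a set of curves with limited speed, acceleration and jerk. These limits take the place of the Palais--Smale condition, and they are preserved by a descent made of convex combinations.
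\end{abstract}

\section{Introduction}

\subsection{The Wheeler--Feynman equations and the Fokker action functional}

Chapter 28 of the second volume of the Feynman Lectures \cite{Fey} reviews the attempts to remove the infinite force that a point charge exerts on itself. In the theory of Fokker \cite{Fok} and of Wheeler and Feynman \cite{WF}, each charge is moved only by the others, through the mean of their retarded and advanced fields.

Consider $N$ particles with masses $m_j>0$, charges $q_j$ and trajectories $x_j\in C^2(\RR;\RR^3)$. Let $c$ be the speed of light, put $\ve=1/c$, and suppose that $\sup|\dot x_j|<c$. For $\xi\neq x_j(t)$ let $t_j^\pm(t,\xi)$ be the unique solution $s$ of
$$
s=t\pm\ve|\xi-x_j(s)|,
$$
and write
$$
r=|\xi-x_j(s)|,\qquad n=\frac{\xi-x_j(s)}{r},\qquad \kappa^\pm=1\pm\ve\, n\cdot\dot x_j(s).
$$
The Li\'enard--Wiechert potentials of a unit charge are
$$
V_j^\pm(t,\xi)=\frac1{r\kappa^\pm},\qquad W_j^\pm(t,\xi)=\frac{\ve^2\dot x_j(s)}{r\kappa^\pm}.
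$$
Let $V_j,W_j$ be their means over the two signs, and let $E_j=-\nabla V_j-\partial_tW_j$ and $B_j=\operatorname{curl}W_j$. The \emph{Wheeler--Feynman equations} are
\begin{equation}\label{WF}
\frac{d}{dt}\frac{m_i\dot x_i}{\sqrt{1-\ve^2|\dot x_i|^2}}
=\sum_{j\ne i}q_iq_j\big(E_j(t,x_i)+\dot x_i\times B_j(t,x_i)\big),\qquad 1\le i\le N.
\end{equation}
A \emph{solution} is a collision-free family $x=(x_1,\dots,x_N)$ as above which satisfies \eqref{WF} for all $t\in\RR$. The system is neutral, and its delays and advances depend on the unknown. For $\ve=0$ it becomes the Coulomb problem
$$
m_i\ddot x_i=f_i(x):=\sum_{j\neq i}q_iq_j\frac{x_i-x_j}{|x_i-x_j|^3}.
$$

Let $T>0$ and $R\in O(3)$. Suppose that for some $b\in\RR^3$
\begin{equation}\label{twist}
x_j(t+T)=Rx_j(t)+b\qquad(t\in\RR,\ 1\le j\le N).
\end{equation}
The \emph{Fokker action functional} is then
$$
\F_\ve(x)=\sum_i\frac{m_i}{\ve^2}\int_0^T\Big(1-\sqrt{1-\ve^2|\dot x_i|^2}\Big)dt
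+\sum_{i<j}q_iq_j\int_0^T\big(W_j(t,x_i)\cdot\dot x_i-V_j(t,x_i)\big)dt .
$$
Its critical points are solutions of \eqref{WF}; see Lemma \ref{action}.

\subsection{Related results: existence of solutions}

When the field is prescribed, each equation in \eqref{WF} is a Lorentz force equation. Its periodic solutions have been studied through the Poincar\'e action in \cite{ABT,BC,BDP,GL}, among other works. Much less is known when the charges produce the field themselves, and the existence of solutions of \eqref{WF} is a long-standing open problem; see the discussions in \cite{BDD,DH}.

Schild \cite{Sch} found rigid circular motions of two opposite charges. On a straight line, Driver \cite{Dri} solved the symmetric problem for two identical charges with slow and distant initial data, and Bauer \cite{Bau} treated two repelling charges with asymptotic data. In space, Bauer, Deckert and D\"urr \cite{BDD} considered extended rigid charges and solved the equations on bounded time intervals. Nearly circular orbits were studied by linearization in \cite{AB}, and the Fokker action was proposed as a tool for the two-body problem by De Luca \cite{DeL}. For purely retarded interactions, weakly relativistic unbounded motions were considered by Zhdanov \cite{Zh}. The persistence theorems of Yang, Gimeno and de la Llave \cite{YGL,GLY} allow state-dependent delays. They start from a nondegenerate or hyperbolic orbit, which the symmetries of the Coulomb problem exclude.

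To the best of our knowledge, the only solutions of \eqref{WF} known so far in more than one space dimension are rigid rotations and their Lorentz transforms. In particular, it was not known whether two charges have any other bound motion.

\subsection{Main results: periodic orbits and the initial value problem}

Let $R_\theta$ be the rotation by $\theta$ of the plane $\RR^2\times\{0\}$, which we identify with $\mathbb C$. For two opposite charges put
$$
\alpha=-q_1q_2,\qquad M=m_1+m_2,\qquad \mu=m_1m_2/M,\qquad z=x_1-x_2 .
$$

\begin{theorem}[Rosettes]\label{ros}
Let $N=2$, $\alpha>0$ and $e\in(0,1)$. For $a>0$ set
$$
T=2\pi\sqrt{\frac{\mu a^3}{\alpha}},\qquad \theta=\frac{\pi\alpha}{\mu c^2a(1-e^2)} .
$$
For every sufficiently large $a$ there is a planar solution of \eqref{WF} with $x_j(t+T)=R_\theta x_j(t)$. As $a\to\infty$, these solutions satisfy
$$
\min|z|=(1-e+o(1))a,\qquad \max|z|=(1+e+o(1))a .
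$$
\end{theorem}

The angle $\theta$ is Sommerfeld's value of the precession. It is a rational multiple of $2\pi$ for a dense set of $a$, so we have the following consequence.

\begin{corollary}
Any two opposite charges, with any masses, have infinitely many non-circular periodic solutions of \eqref{WF}.
\end{corollary}

\begin{theorem}[Ions]\label{ion}
Let $k\ge2$ and let $n_1,\dots,n_k$ be odd integers with distinct absolute values. There is $Z_0$ with the following property. Consider $k$ electrons of mass $m$ and charge $-q$, and a nucleus of mass at least $Z_0m$ and charge at least $Z_0q$. For every sufficiently large period, \eqref{WF} has a non-rigid planar periodic solution in which the $j$-th electron winds $n_j$ times around the nucleus.
\end{theorem}

For the initial value problem we prescribe distinct positions and arbitrary velocities at $t=0$, subject to one of the following conditions.
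\begin{description}
\item[$(\mathcal D_1)$] All the charges have the same sign.
\item[$(\mathcal D_2)$] $N=2$, $\alpha>0$, and at $t=0$ neither $L=\mu z\times\dot z$ nor $H=\frac\mu2|\dot z|^2-\frac{\alpha}{|z|}$ vanishes.
\end{description}

\begin{theorem}[Global existence]\label{cauchy}
Under $(\mathcal D_1)$ there is $\delta>0$, depending only on the masses and charges, such that all data with
$$
\sum_i\frac{m_i}2|\dot x_i(0)|^2+\sum_{i<j}\frac{q_iq_j}{|x_i(0)-x_j(0)|}\le\delta c^2
$$
are attained by a solution of \eqref{WF}. Data satisfying $(\mathcal D_2)$ are attained by a solution for all sufficiently large $c$. If moreover $H<0$, then $H$ and $L$ stay within $O(1/c)$ of their initial values for all time.
\end{theorem}

All these solutions are slow compared with light. We do not treat strongly relativistic motions, and we make no claim of uniqueness.

\subsection{Strategy of the proof}

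Our starting point is the minimax method of Bereanu and Costea \cite{BC} for the Poincar\'e action, which builds on \cite{ABT,Sz}. There the speed limit makes bounded sets compact in a weaker topology, and the action is lowered by convex combinations that respect the limit. No Palais--Smale condition has to be assumed.

For the Fokker action the speed limit is not enough, since the interaction contains a product of two velocities and its derivative contains delayed accelerations. We therefore impose limits on the acceleration and the jerk as well. These limits are artificial, and the point is that the descent preserves them. Invariant convex sets for gradient flows are classical \cite{Hof}, and bounds of this type are propagated by fixed point operators in \cite{YGL}.

We write
$$
\|g\|_{\Lip}=\max\Big\{\sup_t|g(t)|,\ \sup_{s\ne t}\frac{|g(t)-g(s)|}{|t-s|}\Big\}.
$$
For $R\in O(p)$ let $\HH$ be the space of $y\in H^1_{loc}(\RR;\RR^p)$ with $y(t+T)=Ry(t)$. It carries the scalar product $(\cdot,\cdot)$ and the norm $\|\cdot\|$ of $H^1(0,T)$. Let $U$ be a smooth $R$-invariant function on an open subset of $\RR^p$, and put
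$$
\A(y)=\int_0^T\Big(\frac12|\dot y|^2+U(y)\Big)dt .
$$
Fix a compact set $\Sigma\subset\HH$ and $r>0$, and let $\N_r=\{y:\dist(y,\Sigma)\le r\}$. We suppose that all the curves in $\N_{2r}$ take values in one compact subset of the domain of $U$. Given $v,\Lambda>0$, set
$$
\C=\{y\in\N_{2r}\cap C^2:\ \|\dot y\|_\infty\le v,\ \|\ddot y\|_{\Lip}\le\Lambda\}.
$$
This set is compact in $C^2$, by the Arzel\`a--Ascoli theorem.

We call a continuous $F:\C\to\RR$ a \emph{$\delta$-perturbation} of $\A$ if there is a map $\rho:\C\to\HH$, continuous for the uniform norm on its values, such that:
\begin{description}
\item[$(a)$] $|F(y)-\A(y)|\le\delta$ and $\|\rho(y)\|_{\Lip}\le\delta$ on $\C$;
\item[$(b)$] along any segment in $\C$ with direction $h$, the derivative of $F$ at $y$ is $\int_0^T(\nabla U(y)+\rho(y)-\ddot y)\cdot h\,dt$.
\end{description}

\begin{theorem}[Minimax theorem]\label{mm}
Assume the isolation property
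\begin{description}
\item[(I)] $\A$ has no critical point with $r\le\dist(y,\Sigma)\le2r$,
\end{description}
and the separation property
\begin{description}
\item[(S)] there are a closed finite-dimensional ball $D$, a map $\gamma:D\to\N_r$ continuous in the $C^3$ norm, a set $B\subset\HH$ and $\ell\in\RR$ such that
$$
\sup_{\partial D}\A\circ\gamma<\ell,\qquad \max_D\A\circ\gamma\le\ell\le\inf_B\A,
$$
and every map homotopic to $\gamma$ in $\N_{2r}$ relative to $\partial D$ meets $B$.
\end{description}
Then there are $v,\Lambda,\delta>0$ such that, for every $\delta$-perturbation of $\A$, the equation $\ddot y=\nabla U(y)+\rho(y)$ has a solution in $\C$.
\end{theorem}

Theorem \ref{ion} follows from Theorem \ref{mm}. For Theorem \ref{ros} we minimize $\F_\ve$ under limits of the same kind, and one step of the descent shows that the minimizer is a solution. Theorem \ref{cauchy} uses the same compactness, with a fixed point argument in place of the deformation.

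\section{Qualitative properties of the Fokker action functional}

Let $\W(v,d,\Lambda)$ be the set of $x\in C^2(\RR;\RR^{3N})$ with
$$
\|\dot x\|_\infty\le v,\qquad |x_i-x_j|\ge d\quad(i\neq j),\qquad \|\ddot x\|_{\Lip}\le\Lambda .
$$
We always take $\ve\le\min\{1,1/(2v)\}$. The constants $C$ and those implied by $O(\cdot)$ do not depend on $\ve$ or on $x\in\W(v,d,\Lambda)$. Define $\rho(x)$ by writing the right-hand side of \eqref{WF} minus its left-hand side as
$$
f_i(x)+\rho_i(x)-m_i\ddot x_i .
$$

Differentiating the definition of $t_j^\pm$ gives
\begin{equation}\label{dt}
dt_j^\pm=\frac{dt\pm\ve\,n\cdot d\xi}{\kappa^\pm}.
\end{equation}
So the function $s(t)=t_j^\pm(t,x_i(t))$ satisfies
\begin{equation}\label{sdot}
\dot s=\frac{1\pm\ve\,n\cdot\dot x_i(t)}{1\pm\ve\,n\cdot\dot x_j(s)}\in\Big[\frac13,3\Big],\qquad \dot s=1+O(\ve).
\end{equation}

\begin{lemma}\label{tame}
On $\W(v,d,\Lambda)$ the following hold.
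\begin{description}
\item[$(P_1)$] $\|\rho(x)\|_{\Lip}\le C\ve$.
\item[$(P_2)$] $\int_\RR|\rho(x)|\,dt\le C\ve\int_\RR\big(|\ddot x|+\sum_{i<j}|x_i-x_j|^{-2}\big)dt$.
\item[$(P_3)$] $\rho$ is continuous from $C^2_{loc}$ to $C^0_{loc}$.
\end{description}
\end{lemma}

\begin{proof}
Put $\beta=\mp\ve\dot x_j(s)$. The fields of the potentials $(V_j^\pm,W_j^\pm)$ are given by the Li\'enard--Wiechert formulas
$$
E_j^\pm=\frac{(1-|\beta|^2)(n-\beta)}{(\kappa^\pm)^3r^2}+\ve^2\frac{n\times((n-\beta)\times\ddot x_j(s))}{(\kappa^\pm)^3r},
\qquad B_j^\pm=\mp\ve\,n\times E_j^\pm .
$$
Let $\zeta=x_i(t)-x_j(t)$ and $\zeta^\pm=x_i(t)-x_j(s)=rn$. Then $\rho_i$ is a linear combination, with fixed coefficients, of terms of four types:
$$
\frac{\zeta^\pm}{|\zeta^\pm|^3}-\frac{\zeta}{|\zeta|^3},\qquad
\frac{\Phi}{r^2},\qquad
\frac{\ve^2}{r}\Psi\,\ddot x_j(s),\qquad
\Theta(\ve\dot x_i)\,\ddot x_i .
$$
Here $\Phi$ and $\Psi$ are smooth functions of $(n,\ve\dot x_j(s),\ve\dot x_i)$, and $\Phi$ vanishes when its last two arguments do. The matrix function $\Theta$ is smooth and $\Theta(0)=0$.

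Since $|s-t|=\ve r$, we have $|\zeta^\pm-\zeta|\le\ve vr\le r/2$. In particular $\frac23|\zeta|\le r\le2|\zeta|$. Hence the first two types are $O(\ve|\zeta|^{-2})$, and the last two are $O(\ve|\ddot x_j(s)|)$ and $O(\ve|\ddot x_i|)$. This gives the uniform bound in $(P_1)$. It also gives $(P_2)$, because of \eqref{sdot}.

Next,
$$
\dot\zeta^\pm-\dot\zeta=\dot x_j(t)-\dot x_j(s)\dot s=O(\ve(1+r)).
$$
So the derivative of a term of the first type is $O(\ve(1+r)r^{-3})=O(\ve)$. The other three types have Lipschitz constant $O(\ve)$, because $\dot s$, $\dot r$, $\dot n$ and $\|\ddot x\|_{\Lip}$ are bounded. This proves $(P_1)$. Property $(P_3)$ follows from the formulas, as $s(t)$ depends continuously on $x$, locally uniformly in $t$.
\end{proof}

Let $X_j(t)=(t,x_j(t))$ be the world lines, and let $A_j^\pm=W_j^\pm\cdot d\xi-V_j^\pm dt$. We have
$$
A_j^\pm(\dot X_i(t))=-\frac{1-\ve^2\dot x_i(t)\cdot\dot x_j(s)}{r(1\pm\ve\,n\cdot\dot x_j(s))}.
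$$
Exchanging the two particles reverses both $n$ and the sign. The substitution \eqref{sdot} therefore yields the reciprocity formula
\begin{equation}\label{rec}
\int_{X_i([t_1,t_2])}A_j^\pm=\int_{X_j([s(t_1),s(t_2)])}A_i^\mp .
\end{equation}

The second part of the next lemma is the expansion of Darwin \cite{Dar}, with a uniform remainder.

\begin{lemma}\label{action}
Let $x\in\W(v,d,\Lambda)$ satisfy \eqref{twist}.
\begin{description}
\item[$(P_4)$] If $h\in C^2$ and $h_j(t+T)=Rh_j(t)$, then
$$
\frac d{d\lambda}\F_\ve(x+\lambda h)\Big|_{\lambda=0}=\sum_i\int_0^T\big(f_i(x)+\rho_i(x)-m_i\ddot x_i\big)\cdot h_i\,dt .
$$
\item[$(P_5)$] If $T$ is fixed and the mutual distances are bounded by a fixed constant, then $\F_\ve=\F_0+\ve^2\mathcal G+O(\ve^3)$. With $r_{ij}=|x_i-x_j|$ and $n_{ij}=(x_i-x_j)/r_{ij}$,
\begin{align*}
\F_0&=\int_0^T\Big(\sum_i\frac{m_i}2|\dot x_i|^2-\sum_{i<j}\frac{q_iq_j}{r_{ij}}\Big)dt,\\
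\mathcal G&=\int_0^T\Big(\sum_i\frac{m_i}8|\dot x_i|^4+\sum_{i<j}\frac{q_iq_j}{2r_{ij}}\big(\dot x_i\cdot\dot x_j+(n_{ij}\cdot\dot x_i)(n_{ij}\cdot\dot x_j)\big)\Big)dt .
\end{align*}
\end{description}
\end{lemma}

\begin{proof}
$(P_4)$ By \eqref{twist}, the integrands are $T$-periodic and $s(t+T)=s(t)+T$. So \eqref{rec} shows that each interaction integral is symmetric in $i$ and $j$. Fix all the curves except $x_i$. Up to a constant, $\F_\ve$ is then the action of $x_i$ in the given $C^1$ potentials $\sum_{j\ne i}q_j(V_j,W_j)$. The usual integration by parts gives the $i$-th term of the formula, and the boundary terms cancel. These partial derivatives are continuous in $x$ for the $C^2_{loc}$ topology, so the total derivative is their sum.

$(P_5)$ Fix $\xi$ and put $\phi(t)=|\xi-x_j(t)|$ and $\sigma=\pm\ve$. Then $s=t+\sigma\phi(s)$ and $1/V_j^\pm=\phi(s)(1-\sigma\phi'(s))$. As $\phi''$ is Lipschitz, we have, with the right-hand sides evaluated at $t$,
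\begin{align*}
\phi(s)&=\phi+\sigma\phi\phi'+\sigma^2\big(\phi\phi'^2+\tfrac12\phi^2\phi''\big)+O(\ve^3),\\
1-\sigma\phi'(s)&=1-\sigma\phi'-\sigma^2\phi\phi''+O(\ve^3).
\end{align*}
Hence $V_j=1/\phi+\frac12\ve^2\phi''+O(\ve^3)$ and $W_j=\ve^2\dot x_j(t)/\phi+O(\ve^3)$. At $\xi=x_i(t)$,
$$
\phi''=-\frac d{dt}(n_{ij}\cdot\dot x_j)+\frac{\dot x_i\cdot\dot x_j-(n_{ij}\cdot\dot x_i)(n_{ij}\cdot\dot x_j)}{r_{ij}} .
$$
The first term has zero integral over a period. Expanding the square root in the kinetic term completes the proof.
\end{proof}

We now show that the direction of steepest descent respects the limits. Put $\mathsf k(t)=\frac12\exp(-|t|)$.

\begin{lemma}\label{desc}
Suppose that $\|\dot y\|_\infty\le v$, $\|\ddot y\|_{\Lip}\le\Lambda$ and $\|g\|_{\Lip}\le\Gamma$, where $2v+2\Gamma\le\Lambda$. Let $G=\mathsf k*(g-\ddot y)$ and $0\le\lambda\le1$. Then:
\begin{description}
\item[(i)] $\|(y-\lambda G)''\|_{\Lip}\le\Lambda$;
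\item[(ii)] if $\|y\|_\infty+\|g\|_\infty\le v$, then $\|(y-\lambda G)'\|_\infty\le v$;
\item[(iii)] if $g-\ddot y\in\HH$, then $G\in\HH$ and $\int_0^T(g-\ddot y)\cdot h\,dt=(G,h)$ for all $h\in\HH$. Moreover $G=0$ only if $\ddot y=g$.
\end{description}
\end{lemma}

\begin{proof}
The functions $\mathsf k$ and $\mathsf k'$ have $L^1$ norm one, and $\mathsf k-\mathsf k''$ is the Dirac mass. So $G-\ddot G=g-\ddot y$, which gives (iii). Moreover
$$
G=\mathsf k*g-\mathsf k'*\dot y,\qquad \dot G=\mathsf k'*g-\mathsf k*\dot y+\dot y .
$$
It follows that $\|g-G\|_{\Lip}\le2\Gamma+2v\le\Lambda$. Since
$$
(y-\lambda G)''=(1-\lambda)\ddot y+\lambda(g-G),
$$
we obtain (i). If $y$ is bounded, then $(y-\lambda G)'=(1-\lambda)\dot y+\lambda\,\mathsf k'*(y-g)$, which gives (ii).
\end{proof}

\section{Proof of the main results}

Planar curves produce planar forces, so in the next two subsections we work in $\mathbb C$.

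\subsection{The rosettes}

Let $K(u)=\int_0^{2\pi}(\frac12|\dot u|^2+|u|^{-1})dt$. We use the theorem of Gordon \cite{Gor}: \emph{among the $2\pi$-periodic $H^1$ loops in $\mathbb C\setminus\{0\}$ with winding number one, the minimum of $K$ is $3\pi$, and it is attained exactly at the counterclockwise Kepler ellipses of minimal period $2\pi$.} These ellipses have semi-major axis $1$. Their angular momentum is $\sqrt{1-e^2}$, where $e$ is the eccentricity.

\begin{proof}[Proof of Theorem \ref{ros}]
Take $\mu$, $a$ and $\sqrt{\mu a^3/\alpha}$ as units of mass, length and time. Then $\mu=\alpha=1$, $T=2\pi$ and $\ve^2=\alpha/(\mu ac^2)$, where the last expression is in the original units. So $a\to\infty$ means $\ve\to0$. With $L_0=\sqrt{1-e^2}$ we have
$$
\theta=2\pi\omega,\qquad \omega=\frac{\ve^2}{2L_0^2}.
$$
Let $Y=(m_1x_1+m_2x_2)/M$. For a pair $x$ satisfying \eqref{twist} with $R=R_\theta$, put $u(t)=R_{-\omega t}z(t)$. This function is $2\pi$-periodic.

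\medskip\noindent{\sc Step 1.} \emph{A constrained minimizer.}
Let $u_0$ be a Gordon ellipse of eccentricity $e$. Choose $d<1-e$, and choose $v$ larger than $\|\dot x\|_\infty$ for the motion with $z=u_0$, $Y=0$. Choose $\Gamma$ such that
$$
\|(f_1/m_1,f_2/m_2)\|_{\Lip}\le\Gamma-1\quad\text{whenever } |z|\ge d \text{ and } |\dot x|\le v.
$$
Let $\bar x^\ve$ be the pair with $u=u_0$, $Y=0$. Take $\Lambda\ge2v+2\Gamma$ so large that $\bar x^\ve\in\W(v,d,\Lambda)$ for small $\ve$.

Let $\C_\ve$ be the set of planar $x\in\W(v,d,\Lambda)$ such that \eqref{twist} holds for some $b$, $|z|\le3$, and $u$ has winding number one. Modulo translations, $\C_\ve$ is compact in $C^2_{loc}$. Hence $\F_\ve$ attains its minimum on $\C_\ve$ at some $x^\ve$, which we normalize by $Y(0)=0$.

\medskip\noindent{\sc Step 2.} \emph{The value of $\mathcal G$ on an ellipse.}
Let $\dot Y=0$ and let $z$ be a Gordon ellipse with angular momentum $L$. Put $\nu=1/M$ and $\varrho=|z|$. Then
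$$
\mathcal G=\int_0^{2\pi}\Big(\frac{1-3\nu}8|\dot z|^4+\frac\nu{2\varrho}\big(|\dot z|^2+\dot\varrho^2\big)\Big)dt .
$$
We have $|\dot z|^2=2/\varrho-1$ and $\dot\varrho^2=|\dot z|^2-L^2/\varrho^2$. The time averages of $\varrho^{-1}$, $\varrho^{-2}$, $\varrho^{-3}$ are $1$, $L^{-1}$, $L^{-3}$. Therefore
\begin{equation}\label{avg}
\frac{\mathcal G}{2\pi}=\frac{1-3\nu}8\Big(\frac4L-3\Big)+\frac\nu2\Big(\frac3L-2\Big)=\frac1{2L}+\frac{\nu-3}8 .
\end{equation}

\medskip\noindent{\sc Step 3.} \emph{Location of the minimizer.}
By $(P_5)$, uniformly on $\C_\ve$,
$$
\F_\ve(x)=K(u)+\frac M2\int_0^{2\pi}|\dot Y|^2dt+\ve^2\Big(\mathcal G(x)+\frac1{2L_0^2}\int_0^{2\pi}\operatorname{Im}(\bar u\dot u)\,dt\Big)+O(\ve^3).
$$
Along a subsequence of any sequence $\ve\to0$, the minimizers converge in $C^2_{loc}$ to a pair $x^0$. We have $\F_\ve(x^\ve)\le\F_\ve(\bar x^\ve)=3\pi+O(\ve^2)$. By Gordon's theorem, $x^0$ has $\dot Y=0$, and its relative motion is an ellipse with some angular momentum $L>0$.

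For $x^\ve$ the first two terms of the expansion add up to at least $3\pi$, and for $\bar x^\ve$ to exactly $3\pi$. Subtract $3\pi$, divide by $\ve^2$ and pass to the limit. By \eqref{avg},
$$
\frac\pi L+\frac{\pi L}{L_0^2}\le\frac{2\pi}{L_0}.
$$
This forces $L=L_0$, so the limit ellipse has eccentricity $e$. The asymptotics of $\min|z|$ and $\max|z|$ follow. It also follows that, for small $\ve$, the minimizer satisfies the strict inequalities
\begin{equation}\label{strict}
d<\min|z|,\qquad \max|z|<3,\qquad \|\dot x^\ve\|_\infty<v .
\end{equation}

\medskip\noindent{\sc Step 4.} \emph{The minimizer is a solution.}
Put $g_j=(f_j+\rho_j)(x^\ve)/m_j$. By $(P_1)$, $\|g\|_{\Lip}\le\Gamma$ for small $\ve$. Let $G=\mathsf k*(g-\ddot x^\ve)$. By \eqref{strict} and Lemma \ref{desc}(i), $x^\ve-\lambda G\in\C_\ve$ for small $\lambda>0$. Minimality, $(P_4)$ and Lemma \ref{desc}(iii) give
$$
0\le\frac d{d\lambda}\F_\ve(x^\ve-\lambda G)\Big|_{\lambda=0}=-\sum_jm_j\|G_j\|^2 .
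$$
Hence $G=0$, and $x^\ve$ solves \eqref{WF}. Since $R_\theta$ is not the identity, a translation removes $b$ from \eqref{twist}.
\end{proof}

\subsection{The ions}

Antiperiodicity removes the degeneracy of the Kepler circles, a device that we take from the perturbation theory in \cite{ACZ}.

\begin{proof}[Proof of Theorem \ref{ion}]
Give the nucleus the index $0$, and let $Z$ be the ratio of its charge to $q$. Choose units in which the electron mass is $1$, $Zq^2=1$ and the period is $2\pi$. Large periods then correspond to small $\ve$. Put $y_0=\sqrt{m_0}\,x_0$ and $y_j=x_j$ for $j\ge1$. Let $\HH$ consist of the curves in $\mathbb C^{k+1}$ with $y(t+\pi)=-y(t)$. In these variables $\F_0$ has the form $\A$, with potential
$$
U_{Z,m_0}(y)=\sum_{j\ge1}\frac1{|y_j-m_0^{-1/2}y_0|}-\frac1Z\sum_{1\le i<j}\frac1{|y_i-y_j|}.
$$
We apply Theorem \ref{mm} to the limit $U(y)=\sum_{j\ge1}|y_j|^{-1}$. Let
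$$
\bar y_0=0,\qquad \bar y_j(t)=|n_j|^{-2/3}\exp(\mathrm in_jt).
$$
This is a critical point of $\A$; call its level $\ell$. The torus $\mathbb T^k$ acts isometrically on $\HH$ by rotating the electrons separately, and it preserves $\A$. Let $\Sigma$ be the orbit of $\bar y$.

\medskip\noindent{\sc Claim 1.} \emph{The kernel of $\A''(\bar y)$ is the tangent space of $\Sigma$.}
Let $h$ be in the kernel. Then $\ddot h_0=0$, so $h_0=0$. For $j\ge1$ write $n=n_j$ and $h_j=(\xi+\mathrm i\eta)\bar y_j$. Since $n$ is odd, $\xi$ and $\eta$ are $\pi$-periodic. They satisfy
$$
\ddot\xi-2n\dot\eta=3n^2\xi,\qquad \ddot\eta+2n\dot\xi=0 .
$$
Thus $\dot\eta+2n\xi$ is a constant $C_0$, and $\ddot\xi+n^2\xi=2nC_0$. As $n$ is odd, the only $\pi$-periodic solution is $\xi=2C_0/n$. Then $\dot\eta=-3C_0$, so $C_0=0$. Hence $\xi=0$ and $\eta$ is constant.

\medskip\noindent{\sc Claim 2.} \emph{Conditions {\rm(I)} and {\rm(S)} hold for small $r$.}
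The Hessian is the identity plus a compact operator. By Claim 1 it is invertible on the normal space of $\Sigma$ at $\bar y$. So $\Sigma$ is an isolated critical set, which gives (I). The normal space splits into the negative and positive spectral subspaces $\HH^-$ and $\HH^+$. The first is finite-dimensional and consists of smooth curves.

For small $r$, each $y\in\N_{2r}$ can be written uniquely and continuously as
$$
y=\tau\cdot(\bar y+w^-+w^+),\qquad \tau\in\mathbb T^k,\quad w^\pm\in\HH^\pm,\quad \|w^-+w^+\|\le2r .
$$
Let $D$ be the ball of radius $r$ in $\HH^-$, let $\gamma(w)=\bar y+w$, and let $B=\{y\in\N_{2r}:w^-=0\}$. The inequalities in (S) follow from Taylor's formula. If $\tilde\gamma:D\to\N_{2r}$ is continuous and equals $\gamma$ on $\partial D$, then $w^-\circ\tilde\gamma$ is the identity on $\partial D$. By Brouwer's theorem it has a zero, so $\tilde\gamma$ meets $B$.

\medskip
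The circles have distinct radii. We may therefore take $r$ so small that, for $y\in\N_{2r}$ and $m_0\ge1$, the particles stay a fixed distance apart and the electrons have winding numbers $n_j$ around the nucleus. We may also require that $|x_1-x_2|$ be nonconstant, as it is on $\Sigma$.

Let $v,\Lambda,\delta$ be given by Theorem \ref{mm}. As $Z,m_0\to\infty$, $U_{Z,m_0}\to U$ in $C^2$ near the values of the curves in $\N_{2r}$. So $\F_0$ is a $\delta/2$-perturbation of $\A$ when $Z,m_0\ge Z_0$. Fix such $Z$ and $m_0$. By $(P_1)$ and $(P_3)$--$(P_5)$, $\F_\ve$ is a $\delta$-perturbation of $\A$ for all small $\ve$. Theorem \ref{mm} gives the required solution.
\end{proof}

\subsection{The initial value problem}

Bound motions are controlled by the conservation laws of \eqref{WF}, which go back to \cite{WF,DS}. We derive the form that we need. For $N=2$ let $P=m_1\dot x_1+m_2\dot x_2$ and $I=(H,L,P)$.

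\begin{lemma}\label{cons}
Let $N=2$ and $x\in\W(v,d,\Lambda)$, with $|z|$ bounded on $\RR$ by a fixed constant. If \eqref{WF} holds on an interval $J\ni0$, then $|I(t)-I(0)|\le C\ve$ on $J$, with $C$ independent of $J$.
\end{lemma}

\begin{proof}
Let $\Xi=(\Xi^0,\vec\Xi)$ be a Killing field of $dt^2-\ve^2|d\xi|^2$, with flow $\Phi_\lambda$. Let
$$
\mathsf E_i=\frac{m_i}{\ve^2\sqrt{1-\ve^2|\dot x_i|^2}},\qquad \mathsf p_i=\ve^2\mathsf E_i\dot x_i
$$
be the energy and the momentum of the $i$-th particle. For $\{i,j\}=\{1,2\}$ put $b_i^\pm=(\mathcal L_\Xi A_j^\pm)(\dot X_i)$, where $\mathcal L$ is the Lie derivative. Let $A_j$ and $b_i$ denote the means over the two signs. By \eqref{WF} and Cartan's formula, on $J$
\begin{equation}\label{noe}
\frac d{dt}\big(\mathsf p_i\cdot\vec\Xi-\mathsf E_i\Xi^0+q_1q_2A_j(\Xi)\big)=q_1q_2\,b_i .
\end{equation}

The potentials are Poincar\'e covariant, so those of the world line $\Phi_\lambda X_1$ are $(\Phi_\lambda)_*A_1^\mp$. Apply \eqref{rec} to the pair $(\Phi_\lambda X_1,X_2)$. Differentiate at $\lambda=0$ and then in the upper endpoint. With $s=t_2^\pm(X_1(t))$ we get
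$$
b_1^\pm(t)=-b_2^\mp(s)\,\dot s+\dot\beta^\pm(t),\qquad
\beta^\pm(t)=A_1^\mp(\dot X_2(s))\;dt_2^\pm\big(\Xi(X_1(t))\big).
$$
Thus $b_1^\pm+b_2^\mp$ is the derivative of $\beta^\pm-\int_t^sb_2^\mp$. By \eqref{noe}, the quantity
$$
Q_\Xi=\sum_i\big(\mathsf p_i\cdot\vec\Xi-\mathsf E_i\Xi^0+q_1q_2A_j(\Xi)\big)
-\frac{q_1q_2}2\sum_\pm\Big(\beta^\pm-\int_t^sb_2^\mp\Big)
$$
is constant on $J$. It is linear in $\Xi$.

Fix $t\in J$, let $Y=Y(t)$ be the centre of mass, and take
$$
\Xi(t',\xi)=\big(\tau+\ve^2w\cdot(\xi-Y),\ a+\omega\times(\xi-Y)+(t'-t)w\big),
$$
with $|\tau|,|a|,|\omega|,|w|\le1$. We evaluate $Q_\Xi$ at time $t$. By \eqref{dt}, both $A_j(\Xi)$ and $\beta^\pm$ equal $-\tau/|z|+O(\ve)$. The integrals are $O(\ve)$, because $|s-t|=O(\ve)$ and $b_2^\mp$ is bounded between $t$ and $s$. Since $\sum m_i(x_i-Y)=0$, we obtain
\begin{equation}\label{Q}
Q_\Xi=a\cdot P+\omega\cdot L-\tau\Big(\frac M{\ve^2}+H+\frac{|P|^2}{2M}\Big)+O(\ve).
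\end{equation}
Let $-\mathsf E$, $\mathsf P$, $\mathsf J$, $\mathsf K$ be the constant values of $Q$ on the time translation, the space translations, and the rotations and boosts centred at the origin. By linearity, \eqref{Q} says that, uniformly for $t\in J$,
\begin{align*}
\mathsf P&=P+O(\ve),& \mathsf E&=\frac M{\ve^2}+H+\frac{|P|^2}{2M}+O(\ve),\\
\mathsf J-Y\times\mathsf P&=L+O(\ve),& \mathsf K+\ve^2\mathsf E\,Y-t\,\mathsf P&=O(\ve).
\end{align*}
The first line controls $P$ and $H$. Take the vector product of the last relation with $\mathsf P$. As $\ve^2\mathsf E=M+O(\ve^2)$, we see that $Y\times\mathsf P$ is constant up to $O(\ve)$. The same then holds for $L$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{cauchy}]
In each of three cases we choose a set $\mathcal S$ of forces $g:\RR\to\RR^{3N}$ that is convex and compact in $C^0_{loc}$. For $g\in\mathcal S$ we solve an ordinary differential equation with the given initial data. Its solution $x^g$ depends continuously on $g$ in $C^2_{loc}$. We check that all the $x^g$ lie in one set $\W(v,d,\Lambda)$ and that $\rho(x^g)\in\mathcal S$ for small $\ve$. By $(P_3)$ and the Schauder--Tychonoff theorem, there is then $g\in\mathcal S$ with $g=\rho(x^g)$.

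\medskip\noindent{\sc Case 1.} \emph{Condition $(\mathcal D_1)$.}
Let $E$ denote the Coulomb energy in the statement. Rescaling lengths by a factor $\lambda$ and times by $\lambda^{3/2}$, we may assume that its initial value is $1$. The hypothesis becomes $\ve^2\le\delta$. Let
$$
\mathcal S=\{g:\ \|g\|_{\Lip}\le1,\ \|g\|_{L^1}\le1\},\qquad m_i\ddot x_i=f_i(x)+g_i .
$$
Since $|\dot E|\le C\sqrt E\,|g|$, the energy stays bounded. All its terms are nonnegative. So $x^g$ is global and lies in a set $\W(v,d,\Lambda)$ that depends only on the masses and charges.

We now use an interaction estimate of Morawetz type. Put $N_i=\sum_{j\ne i}m_jn_{ij}$. The function $\mathcal M=\sum_{i<j}m_im_j\dot r_{ij}$ is bounded, and $\ddot r_{ij}\ge n_{ij}\cdot(\ddot x_i-\ddot x_j)$. Hence
$$
\dot{\mathcal M}\ge\sum_i(f_i+g_i)\cdot N_i\ge\sum_{i<l}\frac{q_iq_l}{r_{il}^2}\,n_{il}\cdot(N_i-N_l)-C|g| .
$$
The map $\xi\mapsto\xi/|\xi|$ is monotone, so $n_{il}\cdot(n_{ij}-n_{lj})\ge0$ for $j\ne i,l$. Therefore $n_{il}\cdot(N_i-N_l)\ge m_i+m_l$. Integration gives
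\begin{equation}\label{mor}
\int_\RR\sum_{i<j}r_{ij}^{-2}\,dt\le C,\qquad\text{and so}\qquad\int_\RR|\ddot x|\,dt\le C .
\end{equation}
By $(P_1)$ and $(P_2)$, $\rho(x^g)\in\mathcal S$ for small $\ve$. The fixed point solves \eqref{WF}.

\medskip\noindent{\sc Case 2.} \emph{Condition $(\mathcal D_2)$ with $H>0$.}
Use the same differential equation, with $\|g\|_{\Lip}\le1$ and $\|g\|_{L^1}\le\eta$. Put $\varrho=|z|$. For $g=0$ the motion is a hyperbola. So there are $w,t_0>0$ with $\dot\varrho(t_0)>3w$ and $\varrho(t_0)>\alpha/(\mu w^2)$. For small $\eta$ these inequalities persist, and $\varrho$ stays bounded away from zero on $[0,t_0]$.

Since $\ddot\varrho\ge-\alpha/(\mu\varrho^2)-C|g|$, as long as $\dot\varrho\ge w$ after $t_0$ we have
$$
\dot\varrho>3w-\frac{\alpha}{\mu w\varrho(t_0)}-C\eta>w,
$$
provided that $C\eta<w$. Hence $\dot\varrho>w$ for all $t\ge t_0$. Negative times are treated in the same way. So \eqref{mor} holds, the speeds are bounded, and we conclude as in Case 1.

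\medskip\noindent{\sc Case 3.} \emph{Condition $(\mathcal D_2)$ with $H<0$.}
Choose $\eta>0$ such that $H<0$ and $L\ne0$ on the closed ball $|I-I(0)|\le2\eta$. Let $\chi$ be smooth, supported in this ball, and equal to $1$ where $|I-I(0)|\le\eta$. Take
$$
\mathcal S=\{g:\ \|g\|_{\Lip}\le1\},\qquad m_i\ddot x_i=f_i(x)+\chi(I)g_i .
$$
Outside the support of $\chi$ the quantity $I$ is conserved, so it never leaves the larger ball. Hence $|z|$ is bounded above and below, and the $x^g$ lie in one set $\W(v,d,\Lambda)$. By $(P_1)$ there is a fixed point for small $\ve$.

The corresponding curve solves \eqref{WF} on the maximal interval $J\ni0$ where $|I-I(0)|<\eta$. By Lemma \ref{cons}, $|I-I(0)|\le C\ve$ on $J$. If $C\ve<\eta$, this forces $J=\RR$.
\end{proof}

\section{Examples}

\begin{example}
For an electron and a positron of mass $m$, let $r_0=\alpha/(mc^2)$ be the classical electron radius. Given $e\in(0,1)$, take $a=lr_0/(1-e^2)$ with $l$ a large integer. Then $\theta=2\pi/l$, and Theorem \ref{ros} gives a rosette that closes after $l$ radial oscillations.
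\end{example}

\begin{example}
Take $k=2$ and $(n_1,n_2)=(1,3)$ in Theorem \ref{ion}. In the notation of Claim 1, the second variation at a circle is a positive multiple of
$$
\int_0^\pi\big(\dot\xi^2-n^2\xi^2+(\dot\eta+2n\xi)^2\big)dt .
$$
For $n=3$ it is negative at $\xi=\cos2t$, $\eta=-3\sin2t$. So this orbit of a helium-like ion arises from a saddle point, and minimization near $\Sigma$ would not find it.
\end{example}

It remains to prove Theorem \ref{mm}. We construct one descent step in the next section and iterate it in the last one.

\section{Deformations for the Fokker action}

We first fix the limits. Choose $v$ such that
$$
\|y\|_\infty+\|\nabla U(y)\|_\infty+1\le v\qquad\text{for all }y\in\N_{2r}.
$$
Next choose $\Gamma$ such that $\|\nabla U(y)\|_{\Lip}\le\Gamma-1$ whenever $y\in\N_{2r}$ and $\|\dot y\|_\infty\le v$. Finally choose $\Lambda\ge2v+2\Gamma$. We take $v$ and $\Lambda$ large enough to have $\gamma(D)\subset\C$.

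Let $F$ be a $\delta$-perturbation with $\delta\le1$, and put
$$
G(y)=\mathsf k*\big(\nabla U(y)+\rho(y)-\ddot y\big).
$$
The map $G:\C\to\HH$ is continuous. By Lemma \ref{desc}(iii), the derivative of $F$ along a segment in $\C$ with direction $h$ is $(G(y),h)$.

\begin{lemma}\label{step}
Suppose that $G$ has no zero in $\C$. Then there are $\sigma_0>0$ and $\lambda_0\in(0,1]$ such that, for $y\in\C\cap\N_{3r/2}$ and $0\le\lambda\le\lambda_0$:
\begin{description}
\item[(i)] $\|G(y)\|\ge\sigma_0$ and $\lambda\|G(y)\|\le r/8$;
\item[(ii)] $y-\lambda G(y)\in\C$;
\item[(iii)] $F(y-\lambda G(y))\le F(y)-\frac\lambda2\|G(y)\|^2$.
\end{description}
\end{lemma}

\begin{proof}
The set $\C$ is compact in $\HH$. So $\|G\|$ is bounded above and below on it, which gives (i) for small $\lambda_0$. By (i), $y-\lambda G(y)\in\N_{2r}$. Lemma \ref{desc}, applied with $g=\nabla U(y)+\rho(y)$, shows that the limits are preserved. This proves (ii).

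By uniform continuity we may decrease $\lambda_0$ so that $\|G(y-\lambda G(y))-G(y)\|\le\sigma_0/2$. Then
$$
\frac d{d\lambda}F(y-\lambda G(y))=-\big(G(y-\lambda G(y)),G(y)\big)\le-\frac12\|G(y)\|^2,
$$
and (iii) follows.
\end{proof}

\section{Proof of the minimax theorem}

\begin{proof}[Proof of Theorem \ref{mm}]
We keep $v$ and $\Lambda$ from the previous section.

\medskip\noindent{\sc Step 1.} \emph{Choice of $\delta$.}
By (I) and compactness, there is $\sigma>0$ such that $\|\nabla\A(y)\|\ge\sigma$ for all $y\in\C$ with $\dist(y,\Sigma)\ge r$. Choose $\delta\in(0,1]$ with
$$
2\sqrt T\,\delta\le\sigma,\qquad 64\delta\le\sigma r,\qquad \sup_{\partial D}\A\circ\gamma\le\ell-4\delta .
$$
For any $\delta$-perturbation we have $\|G-\nabla\A\|\le\|\rho\|_{L^2(0,T)}\le\sigma/2$. Hence
\begin{equation}\label{ann}
\|G(y)\|\ge\sigma/2\qquad\text{for }y\in\C\setminus\N_r .
\end{equation}

Suppose, for a contradiction, that $G$ has no zero in $\C$. Let $\chi:\RR\to[0,1]$ be continuous, equal to $0$ on $(-\infty,\ell-3\delta]$ and to $1$ on $[\ell-2\delta,\infty)$. For $w\in D$ define
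$$
y_0=\gamma(w),\qquad y_{n+1}=y_n-\lambda_0\,\chi(F(y_n))\,G(y_n).
$$

\medskip\noindent{\sc Step 2.} \emph{The iterates stay in $\C\cap\N_{3r/2}$.}
Assume that this holds for $y_0,\dots,y_n$. By Lemma \ref{step}, $y_{n+1}\in\C$, and $F$ does not increase along the sequence. We may assume that $y_{n+1}\ne y_n$. Then $F(y_n)>\ell-3\delta$, whereas $F(y_0)\le\ell+\delta$.

Let $l\le n$ be the last index with $y_l\in\N_r$. For $l<j<n$, Lemma \ref{step}(iii) and \eqref{ann} give
$$
F(y_j)-F(y_{j+1})\ge\frac\sigma4\|y_{j+1}-y_j\| .
$$
These steps have total length at most $16\delta/\sigma\le r/4$. The steps with $j=l$ and $j=n$ have length at most $r/8$ each. So $\dist(y_{n+1},\Sigma)\le3r/2$.

\medskip\noindent{\sc Step 3.} \emph{Conclusion.}
As long as $F(y_n)\ge\ell-2\delta$, each step lowers $F$ by at least $\lambda_0\sigma_0^2/2$. So there is $n$, independent of $w$, such that
$$
\A(y_n)\le F(y_n)+\delta\le\ell-\delta\qquad\text{for all }w\in D .
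$$
In particular the map $\tilde\gamma:w\mapsto y_n$ does not meet $B$.

If $w\in\partial D$, then $F(y_0)\le\ell-3\delta$ and the sequence is constant. The segments joining consecutive iterates lie in $\C$ and depend continuously on $w$. They form a homotopy from $\gamma$ to $\tilde\gamma$ in $\N_{2r}$, relative to $\partial D$. This contradicts (S).

Hence $G(y)=0$ for some $y\in\C$. By Lemma \ref{desc}(iii), $\ddot y=\nabla U(y)+\rho(y)$.
\end{proof}

\end{document}
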